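\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\FFF}{{\mathcal{F}}}
\newcommand{\GGG}{{\mathcal{G}}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}

\title[Dynamical systems on surfaces and Dirichlet's unit theorem]
{Dynamical systems on surfaces and \\ the geometric Dirichlet unit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G15; Secondary 14C20, 14G17, 37P55}

\begin{abstract}
Let $f$ be a dominant rational self-map, possibly inseparable, of a
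projective surface over an algebraic closure of a finite field, and let $D$
be a nef divisor with $f^*D\equiv\lambda D$ and $\lambda^2\ne\deg f$.
We prove that $D$ is $\QQ$-effective unless $f$ is essentially a partial
Frobenius map of a surface with split tangent sheaf. We also show that this
exception is necessary, by constructing a partial Frobenius map without
periodic curves in every characteristic $p\geq5$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be an algebraic closure of $\FF_p$ and let $X$ be a normal projective
variety over $k$. A $\QQ$-Cartier divisor on $X$ is called
{\em $\QQ$-effective} if some positive multiple of it has a non-zero section.
On a curve over $k$, every divisor of degree zero has this property. This is
the function field form of Dirichlet's unit theorem, and Moriwaki
\cite[Question~0.2]{Mo} proposed the following extension of it.

\begin{Question}[A. Moriwaki]
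\label{question:Moriwaki}
Is every pseudo-effective $\QQ$-Cartier divisor on $X$ $\QQ$-effective?
\end{Question}

He gave affirmative answers for projective bundles over curves and for
abelian varieties. On surfaces the question reduces to nef divisors $D$ with
$D^2=0$, and it contains Keel's question \cite[Question~0.9]{Keel} whether a
{\em strictly nef} divisor, one of positive degree on every curve, is ample
(see also \cite[Section~1]{Langer1}). One cannot ask for semiampleness, by
Totaro's example \cite{To}.

The arithmetic prototype of Question~\ref{question:Moriwaki} fails for
divisors attached to dynamical systems, as Chen and Moriwaki showed
\cite{CM}. Yuan's example in characteristic zero \cite[Example~3.4]{Mo} is
dynamical too: it comes from multiplication by $2$ on an abelian scheme.
In this paper we study such divisors on surfaces over $k$.

\bigskip
Assume that $\dim X=2$, and let $f:X\dashrightarrow X$ be a dominant rational
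map. Let $a,b:\Gamma\to X$ be the projections from the normalized graph, so
that $f=b\circ a^{-1}$. We call a nef $\QQ$-Cartier divisor $D$ an
{\em eigendivisor} of $f$, with eigenvalue $\lambda\in\QQ_{>0}$, if
$b^*D\equiv\lambda a^*D$. If $\lambda^2\ne\deg f$, then $D^2=0$, which is the
difficult case of Question~\ref{question:Moriwaki}.

\begin{Question}
\label{question:dynamical}
Is an eigendivisor with $\lambda^2\ne\deg f$ always $\QQ$-effective?
\end{Question}

For a separable map, the ramification formula controls the canonical degree
of an eigendivisor. This is the starting point of Gizatullin's theorem on
parabolic automorphisms (\cite{Gi}; see \cite{XY} for positive
characteristic). An inseparable map satisfies no such formula, and it may act
non-trivially on a surface of general type, in the following way.

Let $Y$ be a normal projective surface whose tangent sheaf is a direct sum
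$\OO_Y(-\omega_1)\oplus\OO_Y(-\omega_2)$, where the Weil divisors $\omega_1$
and $\omega_2$ are nef and not numerically trivial. A
{\em partial Frobenius map} of $Y$ is a finite purely inseparable morphism
$\phi:Y\to Y$ of degree $q>1$ such that
\[
\phi^*\omega_1\equiv q\omega_1\quad\text{and}\quad\phi^*\omega_2\equiv\omega_2.
\]
Write $\Fr$ for the Frobenius $k$-endomorphism attached to a model over a
large finite field. The simplest example is $\Fr\times\mathrm{id}$ on a product
of two curves of genus at least two. Others live on quaternionic Shimura
surfaces modulo split primes, where partial Hasse invariants make $\omega_1$
and $\omega_2$ $\QQ$-effective (cf.\ \cite{Langer2}).

We say that $f$ is {\em of partial Frobenius type} if it is purely inseparable
and the perfect closures of $k(X)$ and $k(Y)$ can be identified, for some
$(Y,\phi)$ as above, so that $f^j=\phi\circ\Fr^b$ with $j,b\in\ZZ$ and $j\ne0$.
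Our main result is the following.

\begin{Theorem}
\label{thm:main}
Let $D$ be an eigendivisor of $f$ with $\lambda^2\ne\deg f$. If $f$ is not of
partial Frobenius type, then $D$ is $\QQ$-effective. In particular, this holds
whenever $f$ is not purely inseparable.
\end{Theorem}

Every nef divisor is an eigendivisor of $\Fr$, with $\lambda^2=\deg\Fr$. So
the next statement has to exclude these maps.

\begin{Proposition}
\label{prop:balanced}
Let $D$ be an eigendivisor of $f$ with $\lambda^2=\deg f$. Assume that no
iterate of $f$ is of the form $\Fr^b$ with $b\geq0$, and that the separable
degree of $f$ is not one of $p,p^2,p^3,\ldots$. Then $D$ is $\QQ$-effective.
\end{Proposition}

The classical examples suggest that Hasse invariants might exist for every
partial Frobenius map. They do not, so the exception in
Theorem~\ref{thm:main} cannot be removed.

\begin{Theorem}
\label{thm:example}
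Assume that $p\geq5$. There are a normal projective rational surface $Y$ over
$k$ and a finite endomorphism $\phi$ of $Y$, of degree $p^2$ and of partial
Frobenius type, which has no periodic curve. It has strictly nef
eigendivisors with eigenvalues $p^2$ and $1$, neither of which is
$\QQ$-effective.
\end{Theorem}

Thus the answer to Question~\ref{question:dynamical} is negative for $p\geq5$,
and partial Frobenius maps are the only source of counterexamples. Our
results stop short in three places. The surface in
Theorem~\ref{thm:example} is singular, so we do not settle Keel's question
for smooth surfaces. We do not treat $p=2,3$ in that theorem. Nor do we know
whether the assumption on the separable degree in
Proposition~\ref{prop:balanced} is needed.

The proof of Theorem~\ref{thm:main} considers all normal surfaces purely
inseparable over or under $X$ at once. Among them $f$ becomes separable.
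Lowering the canonical degree by taking quotients by foliations is a
technique of Rudakov--Shafarevich \cite{RS}, Ekedahl \cite{Ek} and Miyaoka
\cite{Mi}. The map in Theorem~\ref{thm:example} is a Frobenius twist of a
recurrence of Quispel--Roberts--Thompson \cite{QRT}, and the cancellation
which makes it finite is a form of singularity confinement \cite{GRP}. The
obstruction to effectivity is essentially \'Ecalle's iterative residue,
studied in characteristic $p$ by Lindahl and Rivera-Letelier \cite{LR}.

\section{Preliminaries}

All surfaces are normal and projective over $k$. A {\em foliation} on a
surface $Y$ is a saturated subsheaf $\FFF$ of rank one of the tangent sheaf
$\Theta_Y$. We write $\FFF\simeq\OO_Y(-K_{\FFF})$. We use the following
standard facts.

\begin{enumerate}
\renewcommand{\labelenumi}{(F\arabic{enumi})}
\item
Every surface is $\QQ$-factorial, and every negative definite configuration
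of curves on it can be contracted to a projective surface (\cite{Ar}; see
also \cite{Ta}). Numerical and $\QQ$-linear equivalence agree, and
$\QQ$-effectivity can be tested after a generically finite pull-back
\cite[Lemmas~1.3 and 1.4]{Mo}.

\item
If $L$ and $L-K_Y$ are nef, then $L$ is semiample \cite[Theorem~1.4]{MNW}.
If $Y$ is smooth and rational, $L\ne0$ is effective, and
$L\cdot C=K_Y\cdot C=0$ for every component $C$ of $L$, then $L$ is semiample
(\cite{Ma}; see also \cite{To}).

\item
If $\FFF\ne\FFF'$, then $K_{\FFF}+K_{\FFF'}-K_Y$ is linearly equivalent to the
effective divisor of tangency of $\FFF$ and $\FFF'$. This divisor is zero if
and only if $\Theta_Y=\FFF\oplus\FFF'$. If $\FFF$ is not closed under $p$-th
powers, then $(p+1)K_{\FFF}-K_Y$ is linearly equivalent to an effective
divisor, because $\FFF^{\otimes p}\to\Theta_Y/\FFF$ is non-zero.

\item
The $p$-closed foliations $\FFF$ correspond to the finite purely inseparable
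morphisms $\pi:Y\to Y'$ of degree $p$. If $\GGG$ is the foliation on $Y'$
which annihilates $k(Y)^p$, then
\[
\pi^*K_{Y'}\sim K_Y+(p-1)K_{\FFF}\quad\text{and}\quad
\pi^*K_{\GGG}\sim K_Y-K_{\FFF}
\]
(see \cite{RS} and \cite{Ek}).
\end{enumerate}

The following consequence of the classification of surfaces is known to
experts.

\begin{Lemma}
\label{lem:semiample}
Let $L\not\equiv0$ be a nef $\QQ$-divisor on a surface $Y$ with $L^2=0$ and
$K_Y\cdot L\leq0$. Then $L$ is semiample.
\end{Lemma}

\begin{proof}
We may assume that $Y$ is smooth, that $L$ is Cartier, and that $L$ is
positive on every $(-1)$-curve. If $K_Y\cdot L<0$, then $L$ has Iitaka
dimension one by Riemann--Roch, and so it is semiample. Assume that
$K_Y\cdot L=0$.

If $\kappa(Y)\geq0$, then $Y$ is minimal, and $K_Y$ is numerically a multiple
of $L$ by the Hodge index theorem. So (F2) applies to a multiple of $L$.

If $Y$ is rational, we may take $L$ effective by Riemann--Roch. A component
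$C$ with $K_Y\cdot C<0$ would be a $(-1)$-curve or numerically proportional to
$L$, and both are excluded. So $K_Y\cdot C=0$ for every component, and (F2)
applies.

Otherwise $Y$ is a blow-up of a $\PP^1$-bundle $Y_0$ over a curve $B$ of genus
$g\geq1$. Write $L\equiv-\frac a2K_{Y_0/B}+bF-\sum m_iE_i$, where $F$ is a
fiber and the $E_i$ are the total transforms of the exceptional curves. Then
$a>0$, $0\leq m_i\leq a$ and $2ab=\sum m_i^2$, so that
\[
0=K_Y\cdot L=(2g-2)a+\sum m_i(1-m_i/a).
\]
Hence $g=1$ and $m_i\in\{0,a\}$. If there were a first blow-up, both $E_1$ and
$F-E_1$ would contain a $(-1)$-curve, and $L$ would be trivial on one of them.
Therefore $Y=Y_0$ and $-K_Y\equiv 2L/a$ is nef, and (F2) applies again.
\end{proof}

\bigskip
Fix a surface $X$ with function field $K$, and let $\tilde K$ be the perfect
closure of $K$. A {\em form} is a field $M$ with
$K^{p^a}\subseteq M\subseteq K^{p^{-a}}$ for some $a\geq0$. Normalizing a
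Frobenius twist of $X$ in $M$ gives a surface $X_M$ homeomorphic to $X$. For
two forms we put $[M:M']=[M:M'']/[M':M'']$, where $M''$ is any form contained
in both.

Pull-back identifies the $\QQ$-divisors on all the $X_M$ with those on $X$, and
{\em we compute all intersection numbers on $X$}. We write $K_M$ for the
canonical class of $X_M$. Passing from $M$ to $M^p$ multiplies Weil divisors,
and in particular the classes $K_M$ and $K_{\FFF}$, by $p$. For a fixed
$\QQ$-divisor $L$, the degrees $A\cdot L$ of the Weil divisors $A$ on $X_M$ form
a discrete group, which contains the corresponding group of every smaller
form.

Let $f:X\to X$ be a finite morphism of separable degree $d$. For a form $M$,
let $TM$ be the separable closure of $f^*M$ in $\tilde K$. Separable and
purely inseparable extensions are linearly disjoint, so $TM$ is a form and
\[
T(M^p)=(TM)^p,\qquad[TM:TM']=[M:M'],\qquad[M:TM]=\deg f/d.
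\]
The map $f$ induces a finite {\em separable} morphism
\[
h_M:X_{TM}\to X_M
\]
of degree $d$, and $h_M^*=f^*$ on $\QQ$-divisors.

For the rest of this section, $L\not\equiv0$ is a nef $\QQ$-divisor with
$f^*L\equiv\lambda L$, and $\lambda'=\deg f/\lambda$. Then
$f^*A\cdot L=\lambda'(A\cdot L)$ for every $A$. We say that $L$ is
\begin{itemize}
\item
{\em of type $0$} if $K_M\cdot L\leq0$ for some form $M$;
\item
{\em of type I} if it is not of type $0$ and there is a form $M$ such that
$K_{\FFF}\cdot L>0$ for all foliations $\FFF$ on $X_M$;
\item
{\em of type II} otherwise.
\end{itemize}

\begin{Proposition}
\label{prop:typeI}
Assume that $L$ is of type I, and let $M$ be as in the definition. Let $e_n$
be the largest integer with $T^nM\subseteq M^{p^{e_n}}$. Then there are
$\epsilon,C>0$ such that the following hold for all $n\geq0$, and for all
$n\in\ZZ$ if $d=1$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
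\item
$K_{\GGG}\cdot L\geq\epsilon\lambda'^{\,n}$ for every foliation $\GGG$ on
$X_{T^nM}$.
\item
$\lambda'^{\,n}\leq Cp^{e_n}$.
\item
$1\leq[M^{p^{e_n}}:T^nM]\leq C^2\bigl(\lambda/(d\lambda')\bigr)^n$.
\end{enumerate}
In particular $\lambda\geq d\lambda'$, and $\lambda=\lambda'$ if $d=1$.
\end{Proposition}

\begin{proof}
(1) By discreteness, we can choose $\epsilon>0$ with $K_M\cdot L\geq2\epsilon$
and $K_{\FFF}\cdot L\geq\epsilon$ for all foliations $\FFF$ on $X_M$. If $d=1$,
then $f^n$ identifies $X_{T^nM}$ with $X_M$ for every $n\in\ZZ$, and the
assertion follows.

In general, let $n\geq0$ and let $h:X_{T^nM}\to X_M$ be the separable morphism
induced by $f^n$. Then $\GGG\subseteq h^*\Theta_{X_M}$ in codimension one.
Suppose that $K_{\GGG}\cdot L<\epsilon\lambda'^{\,n}$. On the Galois closure of
$h$, measure degrees against the pull-back of $L$ from $X_M$. There the
saturation of $\GGG$ has degree greater than half the degree of the pull-back
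of $\Theta_{X_M}$. A saturated subsheaf of rank one with this property is
unique, so it is the pull-back of a foliation $\FFF$ on $X_M$. Then
$\lambda'^{\,n}(K_{\FFF}\cdot L)\leq K_{\GGG}\cdot L$, a contradiction.

(2) Put $M'=(T^nM)^{p^{-e_n}}$, so that $M'\subseteq M$ and
$M'\not\subseteq M^p$. By (1), it suffices to find a foliation $\GGG$ on
$X_{M'}$ with $K_{\GGG}\cdot L$ bounded above independently of $n$. This is
clear if $M'=M$. Otherwise choose $z\in M\setminus M'$ with $z^p\in M'$, and let
$\GGG$ be the foliation on $X_{M'}$ which annihilates $z^p$. Let
$\pi:X_M\to X_{M'}$ be the natural morphism. The map
$\pi^*\Omega_{X_{M'}}\to\Omega_{X_M}$ is non-zero and kills $d(z^p)$. So it embeds
$\pi^*\OO(K_{\GGG})$ in $\Omega_{X_M}$ in codimension one. As $L$ is nef, the
$L$-degrees of the rank one subsheaves of the reflexive hull of
$\Omega_{X_M}$ are bounded above.

(3) The index equals $(\lambda\lambda'/d)^np^{-2e_n}$, so this follows from (2).
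\end{proof}

Next assume that $L$ is of type II. Every $X_M$ then has a foliation $\FFF_M$
whose class $c(M):=K_{\FFF_M}$ satisfies $c(M)\cdot L\leq0$. Since
$K_M\cdot L>0$, this foliation is unique and $p$-closed by (F3). Let
$M^+\subset M$ be its field of constants. The {\em chain} of $M$ is the
sequence defined by $M_0=M$ and $M_{n+1}=M_n^+$.

\begin{Proposition}
\label{prop:typeII}
Assume that $L$ is of type II. Let $(M_n)$ be the chain of a form, and put
$K_n=K_{M_n}$ and $c_n=c(M_n)$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item
The foliation $\GGG_{n+1}$ on $X_{M_{n+1}}$ which annihilates $M_n^p$ differs
from $\FFF_{M_{n+1}}$. Their divisor of tangency is equivalent to
$c_{n+1}-pc_n$.
\item
For $n\gg0$, we have $c_n\cdot L=0$, and $K_n\cdot L$ is a positive constant.
\item
$(TM_n)$ is the chain of $TM_0$. There are $e,\ell\in\ZZ$ such that
$TM_n=M_{n+\ell}^{p^e}$ for $n\gg0$.
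\item
$\lambda'=p^e$ and $\lambda=dp^{e+\ell}$. For $n\gg0$, the ramification divisor
$R_n$ of $h_{M_n}$ satisfies $R_n\cdot L=0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) By (F4), $K_{\GGG_{n+1}}\equiv K_n-c_n$ has positive $L$-degree, so the two
foliations differ. Now use (F3) and $K_{n+1}\equiv K_n+(p-1)c_n$.

(2) By the last formula, $K_n\cdot L$ is a non-increasing sequence of positive
numbers in a discrete group.

(3) For any form $M$, the quotient $h_M^*(\Theta_{X_M}/\FFF_M)$ has negative
$L$-degree, while $\FFF_{TM}$ has non-negative $L$-degree. So $dh_M$ maps
$\FFF_{TM}$ into $h_M^*\FFF_M$. Thus $\FFF_{TM}$ annihilates $f^*(M^+)$, and hence
its separable extension $T(M^+)$. Comparing indices, we get $(TM)^+=T(M^+)$.

For the second assertion, it is enough to show that the chains of any two
forms eventually agree, up to a shift and a $p^e$-th power. Any two forms are
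connected by inclusions of index $p$, so consider $M'\subset M$ of index $p$,
given by a foliation $\FFF'$. If $\FFF'=\FFF_M$, then $M'=M^+$. Otherwise, let
$\GGG'$ be the foliation on $X_{M'}$ which annihilates $M^p$. By (F3) and (F4),
\[
K_{\GGG'}\cdot L=(K_M-K_{\FFF'})\cdot L\leq c(M)\cdot L\leq0,
\]
so that $(M')^+=M^p$.

(4) Let $\delta>0$ be the constant in (2). For $n\gg0$, the ramification
formula reads $p^eK_{n+\ell}\equiv f^*K_n+R_n$, and hence
\[
(p^e-\lambda')\delta=R_n\cdot L\geq0.
\]
Given $j\geq1$, take $n$ so large that $T^jM_n=M_{n+j\ell}^{p^{je}}$. Then
$p^{-je}(f^j)^*K_n$ is the class of a Weil divisor on $X_{M_{n+j\ell}}$. Its
degree $(\lambda'/p^e)^j\delta$ therefore lies in a discrete group independent
of $j$. So $\lambda'\geq p^e$, which gives $\lambda'=p^e$ and $R_n\cdot L=0$.
Finally, $\lambda\lambda'/d=[M_n:TM_n]=p^{2e+\ell}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

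Let $D$ be an eigendivisor of $f:X\dashrightarrow X$ which is {\em not}
$\QQ$-effective. Then $D\not\equiv0$ and $D^2=0$. We keep the notation
$\lambda'=\deg f/\lambda$, and $d$ is the separable degree of $f$. We first
improve the model $X$.

\begin{Lemma}
\label{lem:contraction}
There are only finitely many curves $C$ with $D\cdot C=0$, and they can be
contracted. After this contraction, $D$ is strictly nef and $f$ is a finite
morphism.
\end{Lemma}

\begin{proof}
By (F1), no non-zero effective divisor is numerically proportional to $D$.
By the Hodge index theorem, every non-zero effective divisor orthogonal to
$D$ therefore has negative square. If $Z=Z_+-Z_-$, where $Z_\pm$ are effective
without common components, then $Z^2\leq Z_+^2+Z_-^2$. So the intersection form
is negative definite on the free group generated by the curves in question.
Hence they are finite in number and contractible, and $D$ descends to a
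strictly nef divisor.

Consider the normalized graph $\Gamma$ on the new model. As
$b^*D\equiv\lambda a^*D$, the morphisms $a$ and $b$ contract the same curves.
Since $(a,b)$ is finite, they contract none. So $a$ is an isomorphism and $b$
is finite.
\end{proof}

From now on we work on this model. Note that $D$ is not of type $0$, by
Lemma~\ref{lem:semiample} and (F1).

\begin{Lemma}
\label{lem:second}
If $\lambda\ne\lambda'$, there is a nef $\QQ$-divisor $D'$ with
$f^*D'\equiv\lambda'D'$, $D'^2=0$ and $D\cdot D'>0$. The eigenvalues $\lambda$ and
$\lambda'$ of $f^*$ on the N\'eron--Severi space are simple.
\end{Lemma}

\begin{proof}
The adjoint $f_*$ of $f^*$ satisfies $f_*D\equiv\lambda'D$, so $f^*$ has a
rational eigenvector $D'$ with eigenvalue $\lambda'$. It is isotropic because
$\lambda'^{\,2}\ne\deg f$. By the Hodge index theorem we may assume that
$D\cdot D'>0$, and the orthogonal complement of $D$ and $D'$ is negative
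definite. On this complement $f^*$ multiplies lengths by
$\sqrt{\lambda\lambda'}$, which lies strictly between $\lambda$ and $\lambda'$.
Hence, for an ample $A$, the nef classes $\lambda'^{\,-n}(f^*)^nA$ tend to a
positive multiple of $D'$, either as $n\to\infty$ or as $n\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We assume that $\lambda\ne\lambda'$ and show that $f$ is of partial Frobenius
type.

Suppose for the moment that $D'$ is of type $0$. By Lemma~\ref{lem:semiample},
it defines a fibration $g:X\to B$ with $g_*\OO_X=\OO_B$, and $f$ descends to a
morphism $f_B:B\to B$ of degree $\lambda'$. Put $E=k(B)$, and let $C$ be the
normalization of $(X\times_B\operatorname{Spec}\bar E)_{\mathrm{red}}$. On a form
with $K_M\cdot D'\leq0$, a general reduced fiber has arithmetic genus at most
one. So $C$ has genus at most one. For a form $M$, we write $E_M$ for the
intersection of $M$ with the perfect closure of $E$. It equals $E^{p^i}$ for
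some $i\in\ZZ$.

\begin{Claim}
\label{claim:fibration}
If $D'$ is of type $0$, then the separable degree of $f_B$ is greater than
one. If moreover $C$ has genus one, then $\lambda<\lambda'$.
\end{Claim}

\begin{proof}
Extend $f_B^*$ to an automorphism $\sigma$ of $\bar E$. Then $f$ induces a
finite $\sigma$-semilinear morphism $\bar f:C\to C$. The pull-back $D_C$ of $D$
has positive degree and satisfies $\bar f^*D_C\sim_{\QQ}\lambda D_C$, so
$\deg\bar f=\lambda$. A closed point $P\in C$ determines a horizontal curve
$\Gamma_P\subset X$. If $F$ is a fiber of $g$, then
\[
H(P):=(D\cdot\Gamma_P)/(F\cdot\Gamma_P)
\]
is a Weil height attached to $D_C$. It is positive because $D$ is strictly nef,
and $H(\bar fP)=(\lambda/\lambda')H(P)$ by the projection formula.

Suppose that $f_B$ has separable degree one. Every automorphism of $B$ has
finite order, so after iterating $f$ we may assume that $f_B$ is induced by a
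power $\Phi$ of $\Fr$, possibly the identity. Then $\bar\Phi:C\to C$ is also
$\sigma$-semilinear, has degree $\lambda'$, and preserves $H$. Two morphisms of
different degrees between curves of the same genus $\leq1$ agree at some
point $P$. This gives $H(P)=(\lambda/\lambda')H(P)$, a contradiction.

Suppose that $C$ has genus one. Choose $P$ with $D_C\sim_{\QQ}(\deg D_C)P$. As
$\bar f_*D_C\sim_{\QQ}D_C$, all the classes $\bar f^nP-P$ are torsion. By the
N\'eron--Tate theorem, $H(\bar f^nP)$ is bounded. Hence $\lambda<\lambda'$.
\end{proof}

\begin{Claim}
$D$ is of type II.
\end{Claim}

\begin{proof}
Otherwise $D$ is of type I. Let $M$, $e_n$ and $\epsilon$ be as in
Proposition~\ref{prop:typeI}. That proposition gives $d>1$ and
$\lambda>\lambda'$. Applied to $D'$, it shows that $D'$ is not of type I.

If $D'$ is of type $0$, then $(f^n)^*E_M\subseteq E_M^{p^{e_n}}$. So the
separable degree of $f_B^n$ is at most $\lambda'^{\,n}p^{-e_n}$, which is bounded.
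This contradicts Claim~\ref{claim:fibration}.

If $D'$ is of type II, apply Proposition~\ref{prop:typeII} to $D'$ and the chain
$(M_n)$ of $M$. We get $\lambda=p^e$ and $\lambda'=dp^{e+\ell}$, so $\ell<0$. Fix
$n\gg0$. For every $j\geq0$, the term of index $n-j\ell$ in the chain of $T^jM$ is
$T^jM_{n-j\ell}=M_n^{p^{je}}$. Along a chain, the number $c(\cdot)\cdot D$ is at
least multiplied by $p$ at each step, by Proposition~\ref{prop:typeII}(1).
Together with Proposition~\ref{prop:typeI}(1), this gives
\[
p^{je}(c_n\cdot D)\geq p^{n-j\ell}\bigl(c(T^jM)\cdot D\bigr)
\geq p^{n-j\ell}\epsilon\lambda'^{\,j}=p^n\epsilon\,d^jp^{je}.
\]
This is impossible for large $j$, as $d>1$.
\end{proof}

Now apply Proposition~\ref{prop:typeII} to $D$ and any chain $(M_n)$, and take
$n\gg0$. The divisors of tangency and of ramification in that proposition are
effective and orthogonal to $D$, so they vanish. Thus $c_{n+1}\equiv pc_n$, the
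class $N:=K_n-c_n$ does not depend on $n$, and
\[
\Theta_{X_{M_n}}=\FFF_{M_n}\oplus\GGG_n,\qquad K_{\GGG_n}\equiv N.
\]
Moreover $h_{M_n}$ is \'etale in codimension one and pulls $\FFF_{M_n}$ back to
$\FFF_{TM_n}$. Hence
\[
f^*c_n\equiv p^{e+\ell}c_n\quad\text{and}\quad f^*N\equiv p^eN=\lambda'N.
\]
Since $N\cdot D>0$, the class $N$ is a positive multiple of $D'$. In particular
$K_n\cdot D'=c_n\cdot D'$.

\begin{Claim}
$D'$ is not of type $0$.
\end{Claim}

\begin{proof}
Suppose that it is, and put $E_n=E_{M_n}$. The index $[E_n:E_{n+1}]$ is $1$ or
$p$. Assume that it is $p$, and choose $t\in E_{n+1}\setminus E_{n+1}^p$. Then
$t\in M_n^p$ and $t\notin M_{n+1}^p$, so $\GGG_{n+1}$ is the only foliation on
$X_{M_{n+1}}$ which annihilates $t$. Hence $t\notin M_{n+2}$, and the next index is
again $p$. It follows that $[E_n:E_{n+\ell}]$ is $1$ or $p^\ell$ for $n\gg0$.

As $h_{M_n}$ is separable, so is the extension
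$f^*E_n\subseteq E_{TM_n}=E_{n+\ell}^{p^e}$. Its degree is therefore the separable
degree $d_B$ of $f_B$, and
\[
p^e=\deg f_B=d_B\,p^e\,[E_n:E_{n+\ell}].
\]
By Claim~\ref{claim:fibration}, $d_B\ne1$, so $d_B=p^{-\ell}$. On geometric generic
fibers, $h_{M_n}$ is then a finite \'etale morphism of degree
$d/d_B=\lambda/\lambda'\ne1$. So $\lambda>\lambda'$. The normalizations of both
reduced fibers have the genus of $C$, so this genus is one by Hurwitz's
formula. This contradicts Claim~\ref{claim:fibration}.
\end{proof}

Consequently $c_n\cdot D'>0$. Comparing $f^*c_n\cdot D'=\lambda(c_n\cdot D')$ with
$f^*c_n\equiv p^{e+\ell}c_n$, we obtain $\lambda=p^{e+\ell}$. Hence $d=1$ and
$\ell\ne0$, and $c_n$ is a positive multiple of $D$.

Put $Y=X_{M_n}$, and let $\Fr$ be the Frobenius over a field $\FF_Q$ over which
$f$ and $M_n$ are defined. Choose $j,b\in\ZZ$ with $j\ell>0$ and $Q^b=p^{je}$. The
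automorphism $\phi=f^j\circ\Fr^{-b}$ of $\tilde K$ satisfies
$\phi^*M_n=M_{n+j\ell}\subset M_n$. So it is a finite purely inseparable
endomorphism of $Y$ of degree $q=p^{j\ell}$, with $\phi^*c_n\equiv qc_n$ and
$\phi^*N\equiv N$. This is a partial Frobenius map.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:balanced}]
Suppose that $D$ is not $\QQ$-effective, and pass to the model of
Lemma~\ref{lem:contraction}. We first show that $d=1$, $\lambda=p^e$ and
$TM=M^{p^e}$ for some form $M$ and some integer $e$.

If $D$ is of type II, then $dp^\ell=1$ by Proposition~\ref{prop:typeII}. Our
assumption gives $d=1$ and $\ell=0$, and we take $M=M_n$ with $n\gg0$.

If $D$ is of type I, with form $M_0$, then $d=1$ by
Proposition~\ref{prop:typeI}, so $\lambda=p^e$ for some $e$. By part (3) of that
proposition, both $ne-e_n$ and $[M_0^{p^{e_n}}:T^nM_0]$ are bounded. So the
fields $(T^nM_0)^{p^{-ne}}$, $n\in\ZZ$, lie in a fixed form, and we take their
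compositum as $M$.

Now an iterate of $f$ equals $\tau\circ\Fr^b$, where $\tau$ is an automorphism of
$X_M$ commuting with $\Fr$. It fixes the classes $D$ and $K_M$, and
$(K_M+tD)^2>0$ for $t\gg0$ because $D$ is not of type $0$. By the Hodge index
theorem, $\tau$ has finite order on the N\'eron--Severi space. So a power of
$\tau$ lies in a group scheme of finite type over $k$, and $\tau$ has finite
order. Thus an iterate of $f$ is a power of $\Fr$, a contradiction.
\end{proof}

\section{A partial Frobenius map without periodic curves}

In this section we prove Theorem~\ref{thm:example}. Let $p\geq5$, $q=p^2$ and
$m=(q+1)/2$. Then $q\equiv1\pmod{24}$ and $m\equiv1\pmod{12}$. Let $c\in\FF_q$ be
a primitive sixth root of unity, so that $\theta:=c^2=c-1$ is a primitive cube
root of unity. Put
\[
B(u)=u^2-2u+c=(u-1)^2+\theta,\qquad
R(u)=c\left(\frac{(u-1)^2}{B(u)}\right)^{m}.
\]
Our map is
\[
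\phi(x,y)=\left(y,\ \frac{R(y)}{x^q}\right),
\]
which is purely inseparable of degree $q$. The key point is the following
local statement.

\begin{Proposition}
\label{prop:local}
Let $g\in k[[u-c]]$ satisfy $g(c)=c$ and
$g^2\equiv c(u-1)^2/B(u)$ modulo $(u-c)^q$. Then there is no non-zero
differential $\eta=h\,(du)^n$, with $n\geq1$ and $h\in k[[u-c]]$, such that
$g^*\eta\in k^\times\eta$.
\end{Proposition}

\begin{proof}
Put $\xi=(u+c)/(u-c)-\theta$ and $\xi_1=g^*\xi$, so that $\xi^{-1}$ is a local
parameter at $c$. Substitution gives
\begin{align*}
\xi_1+\frac1{\xi_1+\theta}+\theta+2&=\frac{4g^2}{g^2-\theta},\\
\theta\xi+\frac1{\xi-1}+\theta+2&=\frac{4(u-1)^2}{1-\theta(u-1)^2}.
\end{align*}
By assumption the right sides agree up to $O(\xi^{2-q})$, and $q\geq25$. Solving
for $\xi_1$ in terms of $w=\theta\xi$, we find
\begin{align*}
\xi_1&=w+\frac{\theta-1}{w}-\frac1{w^2}+\frac{2\theta+1}{w^3}
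+\frac{5\theta+2}{w^4}+\frac{8\theta+6}{w^5}+O(w^{-6}),\\
\xi_1^3&=w^3+3(\theta-1)w-3+\frac{3(1-\theta)}{w}+\frac{9\theta+12}{w^2}
+\frac{12\theta+6}{w^3}+O(w^{-4}).
\end{align*}
Also $\xi_1^{-1}=w^{-1}+(1-\theta)w^{-3}+O(w^{-4})$ and
$\xi_1^{-2}=w^{-2}+O(w^{-4})$. Set
\[
A=\xi^3-3\theta\xi+3\theta^2\xi^{-1}+4(\theta^2-1)\xi^{-2}
\quad\text{and}\quad A_1=g^*A.
\]
These expansions yield
\[
A_1=A-3+\beta A^{-1}+O(\xi^{-4}),\qquad\beta=6(2\theta+1).
\]
Here $\beta\ne0$, because $\beta^2=-108$.

Let $S$ be the set of $s\in\ZZ_{(p)}$ for which there is a formal $1$-form
$\alpha$, with a pole of order exactly one at $c$, such that
$g^*\alpha=(A_1/A)^{-s}\alpha$. The power makes sense because
$A_1/A=1+O(\xi^{-3})$.

\begin{Claim}
If $s\in S$, then $s=-1/(p-1)$.
\end{Claim}

\begin{proof}
Let $Z=\xi+\cdots$ be a cube root of $A$, so that $g^*Z=\theta Z(A_1/A)^{1/3}$.
After scaling, $\alpha=v\,dA/A$ with $v=1+\sum_{i\geq1}v_iZ^{-i}$. The condition
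on $\alpha$ becomes
\[
(g^*v)\bigl(1-\beta Z^{-6}+O(Z^{-7})\bigr)
=\bigl(1-3Z^{-3}+O(Z^{-6})\bigr)^{1-s}v.
\]
The coefficients of $Z^{-1}$ and $Z^{-2}$ give $v_1=v_2=0$. That of $Z^{-3}$ gives
$s=1+ps'$ with $s'\in\ZZ_{(p)}$. The right side is then $v+O(Z^{-3p})$, and the
coefficient of $Z^{-6}$ gives $3v_3=\beta$. Thus
\[
A\alpha=\bigl(3Z^3+\beta+O(Z^{-1})\bigr)\frac{dZ}{Z}
\quad\text{and}\quad
g^*(A\alpha)=(A_1/A)^{-ps'}A\alpha.
\]
Apply the Cartier operator $\mathcal C$. As $p\ne3$ and $\beta\ne0$, the form
$\alpha'=\mathcal C(A\alpha)$ has a pole of order exactly one, and
$g^*\alpha'=(A_1/A)^{-s'}\alpha'$. So $s'\in S$. Repeating this argument, we get
$s=1+p+p^2+\cdots$ in $\ZZ_p$.
\end{proof}

Suppose that $\eta$ exists, and take $n$ minimal.

Assume first that $p$ divides $n$. Then $dh/h$ is invariant under $g$. If
$dh=0$, we can take the $p$-th root of $\eta$. If $dh/h$ is non-zero and regular,
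it is an example with $n=1$. Both contradict the minimality of $n$. So $dh/h$
has a simple pole and $0\in S$, contrary to the claim.

Hence $n$ is prime to $p$. We can then write $\eta=Z^{-j}\alpha^n$, where $\alpha$
has a simple pole and $j\geq n$. As $g^*\alpha/\alpha$ has constant term $1$, the
condition on $\eta$ shows that $-j/(3n)\in S$. Therefore
$1/(p-1)=j/(3n)\geq1/3$, which contradicts $p\geq5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
The two roots $r_\pm=1\pm\sqrt{-1}\,c$ of $B$ lie in $\FF_q$, and $r_+r_-=c$. For
$r\in\{1,r_+,r_-\}$, let $m_r$ be the order of $R$ at $r$. Thus $m_1=q+1$ and
$m_{r_\pm}=-m$. Note that
\[
R(u)=1+O(u)\ \text{at $0$},\qquad R(u)=c+O(u^{-2})\ \text{at $\infty$}.
\]
Let $W\to\PP^1\times\PP^1$ be the weighted blow-up whose six exceptional curves
are given by the monomial valuations
\[
E_r^+:\ v(x-r)=1,\ v(y)=m_r,\qquad
E_r^-:\ v(x)=m_r,\ v(y-r)=q.
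\]
On $W$, the strict transforms of $\{y=0\}$ and $\{y=\infty\}$ have
self-intersection $-(q+1)$, and those of $\{x=0\}$ and $\{x=\infty\}$ have
self-intersection $-(q+1)/q$. These four curves form a cycle, which is negative
definite because $(q+1)^2/q>4$. Let $W\to Y$ be its contraction. The curves on
$Y$ are the six $E_r^\pm$ and the closures of the curves in the torus
$\mathbb G_m^2$.

\begin{Claim}
$\phi$ and $\iota:(x,y)\mapsto(y,x^q)$ are finite endomorphisms of $Y$.
\end{Claim}

\begin{proof}
A birational map of normal projective surfaces which is bijective on curves
is an isomorphism. So it suffices to show that $\phi$ and $\iota$ permute the
valuations of the curves on $Y$, up to scaling. The map $\iota$ preserves the
torus and exchanges $E_r^+$ and $E_r^-$.

Put $z=R(y)/x^q$. The map $\phi$ takes the complement of the three curves
$\{y=r\}$ in the torus bijectively onto the complement of the three curves
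$\{x=r\}$. Along $\{y=r\}$ we have $v(y-r)=1$ and $v(z)=m_r$, and the residue of
$z/(y-r)^{m_r}$ is non-constant. So $\phi$ maps $\{y=r\}$ to $E_r^+$. Along $E_r^-$,
the function $z$ is a unit with non-constant residue. So $\phi$ maps $E_r^-$ to
$\{x=r\}$.

It remains to consider $E_r^+$. Put $1^*=1$ and $r_\pm^*=r_\mp$. The above
expansions of $R$ show that $v(R(y)-rr^*)\geq q+1$ along $E_r^+$. Hence
\[
z-r^*=-(r^*/r)(x-r)^q+(\text{terms of valuation}>q).
\]
So $v(y)=m_r=m_{r^*}$ and $v(z-r^*)=q$, and the residue of $y^q/(z-r^*)^{m_r}$ is
non-constant. Thus $\phi$ maps $E_r^+$ to $E_{r^*}^-$.
\end{proof}

Put $G=E_1^-$ and $G'=E_1^+$, and let $G''$ be the curve $\{y=1\}$ on $Y$. The
zero divisors of $x$, $y$ and $z$ are $(q+1)G$, $(q+1)G'$ and $(q+1)G''$. So
$\phi^*G=G'$ and $\phi^*G'=G''$, and likewise $\iota^*G=G'$ and $\iota^*G'=qG$.
Comparing the fibers of $y$ over $0$ and $1$ gives $(q+1)G'\sim G''+qG$.
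Therefore the divisors
\[
D_1=G'-G\quad\text{and}\quad D_2=qG-G'
\]
satisfy
\[
\phi^*D_1\sim qD_1,\qquad\phi^*D_2\sim D_2,\qquad\iota^*D_1=D_2,\qquad
D_1+D_2=(q-1)G.
\]

The pull-back of $(q+1)G$ to $W$ is numerically a fiber of $x$ plus a
combination of the four contracted curves with positive coefficients. Every
other component of a fiber of $x$ meets one of these four curves. So $G$ is
strictly nef. The classes $(\phi^*)^n(D_1+D_2)\equiv q^nD_1+D_2$ are then nef for
all $n\in\ZZ$, and hence $D_1$ and $D_2$ are nef.

\begin{Claim}
Neither $D_1$ nor $D_2$ is $\QQ$-effective.
\end{Claim}

\begin{proof}
As $\iota^*D_1=D_2$, it suffices to treat $D_2$. The form $dy/y$ has no zero or
pole on the torus, and it has a simple pole along each $E_r^+$. At the generic
point of $E_r^-$ there are toric coordinates $(t,s)$ with $E_r^-=\{t=0\}$ and
$y-r=t^qs^a$, where $a$ is prime to $p$. So $dy/y$ vanishes to order $q$ there.
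The divisors of $x$ and $y$ give $E_{r_+}^\pm+E_{r_-}^\pm\sim_{\QQ}2E_1^\pm$, and
hence
\[
\operatorname{div}(dy/y)=\sum_r(qE_r^--E_r^+)\sim_{\QQ}3D_2.
\]

Suppose that $D_2$ is $\QQ$-effective. Then, for some $n\geq1$, the symmetric
differentials $H\,(dy)^n$ which are regular on the smooth locus of $Y$ form a
non-zero finite-dimensional vector space. Since $\phi^*dy=R'(y)x^{-q}dy\ne0$, the
map $\phi^*$ acts on this space injectively. Let $\eta=H\,(dy)^n$ be an
eigenvector.

We have $B(c)=-1$ and $(c-1)^2=-c$, so that $R(c)=c^2$ and $R'(c)=-c^2$. In
particular, $\phi$ fixes the point $(c,c)$ of the torus. The operation
$g\mapsto R/(g^{\circ-1})^q$, where $g^{\circ-1}$ is the compositional inverse, is an
adic contraction on the series $g=c-c(u-c)+\cdots$. So it has a fixed point
$g$. This series satisfies $g\equiv R/c$ modulo $(u-c)^q$, and hence
\[
g^2\equiv\left(\frac{(u-1)^2}{B(u)}\right)^{q+1}\equiv c\,\frac{(u-1)^2}{B(u)}
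\pmod{(u-c)^q}.
\]

Let $\Lambda$ be the formal curve $y=g(x)$ at $(c,c)$. We have
\[
\phi^*(y-g(x))=R(y)\left(\frac1x-\frac1{g^{\circ-1}(y)}\right)^q,
\]
so $\phi^*\Lambda=q\Lambda$. As $\phi^*H/H$ is a unit at $(c,c)$, the order $j$ of $H$
along $\Lambda$ satisfies $qj=j$, and so $j=0$. In the coordinate $y$, the map
$\phi$ acts on $\Lambda$ as $g$. Thus $\eta|_\Lambda$ is a non-zero regular
differential which $g^*$ multiplies by a constant. This contradicts
Proposition~\ref{prop:local}.
\end{proof}

By Theorem~\ref{thm:main}, $\phi$ is of partial Frobenius type. Suppose that
$\phi^n(C)=C$ for a curve $C$ and some $n\geq1$. Since $\phi$ is bijective,
$(\phi^n)^*C=aC$ for some $a>0$. As $G$ is strictly nef, $C\cdot D_1>0$ or
$C\cdot D_2>0$. The projection formula gives $a=1$ in the first case and $a=q^n$
in the second. By Lemma~\ref{lem:second}, $C$ is numerically a positive multiple
of $D_2$ or of $D_1$, which contradicts the last claim and (F1). So $\phi$ has no
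periodic curve.

Finally, the curves orthogonal to $D_i$ are finite in number by
Lemma~\ref{lem:contraction}, and $\phi$ permutes them. Hence there are none, and
$D_1$ and $D_2$ are strictly nef.
\end{proof}

\end{document}
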